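\documentclass{amsart}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bpi}{{\boldsymbol\pi}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\avg}{avg}

\title[The Coulomb phase of random domino tilings]{The Coulomb phase of
random domino tilings in three and more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 60K35, 82B20; Secondary 05C70, 60C05}

\begin{document}

\begin{abstract}
Random domino tilings of $\Z^d$ with $d\ge3$ are predicted to behave at
large scales like an electric field, with uncovered cells playing the
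part of charges.  We prove that the correlations between dominos have
the predicted dipolar singularity and that two holes interact by
Coulomb's law, in both cases up to constant factors in Fourier space.
In particular, correlations between dominos are not summable, and along
an axis they decay no faster than $|x|^{-d}$.  For a dilute gas of
uncovered cells we prove the exact, rotation-invariant law of Debye and
H\"uckel, as the activity tends to zero outside a set of logarithmic
density zero.  The proofs use no determinants and no expansion in the
dimension.  They combine reflection positivity, the Heilmann--Lieb
theorem, and a method for reconnecting the paths formed by two
superimposed tilings.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the main theorem.}

A random domino tiling feels its boundary from arbitrarily far away.
Cohn, Elkies, and Propp \cite{CEP} measured this effect in the Aztec
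diamond, and went on to ask for a general theory of the local
statistics, fluctuations, and entropy of random tilings.  In the plane
much of that theory now exists, for dominos or for lozenges.  There is
a variational principle \cite{CKP}, the ergodic Gibbs measures are
known \cite{Sheffield,KOS}, and there are general theorems on local
statistics \cite{Aggarwal} and on Gaussian fluctuations
\cite{Kenyon,Huang}.  This work rests on height functions and on
Kasteleyn's determinants, and both are lost in three dimensions.

What survives is a divergence-free flow attached to each tiling.  Huse,
Krauth, Moessner, and Sondhi \cite{HKMS} predicted that this flow
fluctuates like an electric field, a state of affairs now called a
{\sl Coulomb phase} \cite{Henley}.  Such a phase has three signatures.
Dominos are correlated like dipoles; two holes interact by Coulomb's
law; and a dilute gas of holes screens itself as an electrolyte does
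(see \cite{CMS} for the last of these in a related model).

Little of this picture has been proved.  Salmhofer and Seiler \cite{SS}
(for $d\ge4$) and Taggi \cite{Taggi} (for $d\ge3$) used infrared bounds
to show that separating two holes costs only a bounded amount of
entropy.  Chandgotia, Sheffield, and Wolfram \cite{CSW} established a
variational principle in three dimensions.  As far as we know, it has
not been shown for any $d\ge3$ even that correlations between dominos
fail to decay exponentially.  In this article we prove a version of
each of the three predictions.

Fix $d\ge3$, and let $\T=(\Z/L\Z)^d$ with $L\ge4$ even.  We identify
cells with vertices, dominos with edges, and tilings with perfect
matchings.  Put $\eps_x=(-1)^{x_1+\dots+x_d}$, and let $n_e$ be the
indicator that the edge $e$ is occupied.  The {\sl flow} of a matching is
\[
J_i(x)=\eps_x\Bigl(n_{\{x,x+e_i\}}-\frac1{2d}\Bigr).
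\]
An uncovered vertex is a {\sl monomer}.  The {\sl charge} $Q_x$ is
$\eps_x$ if $x$ is a monomer and $0$ otherwise, so that
\begin{equation}\label{gauss}
\sum_i\bigl(J_i(x)-J_i(x-e_i)\bigr)=-Q_x.
\end{equation}

There is one quantity for each prediction.  First, the {\sl structure
factor} of a uniformly random tiling is the matrix
\[
S_{ij}(k)=\sum_x\Cov\bigl(J_i(x),J_j(0)\bigr)\,
e^{\mathrm i k\cdot(x+e_i/2-e_j/2)},\qquad k\in[-\pi,\pi]^d .
\]
In infinite volume it is a priori a measure.  We write
$\tilde k_i=2\sin(k_i/2)$ and
$\Pi_{ij}(k)=\delta_{ij}-\tilde k_i\tilde k_j/|\tilde k|^2$.

Second, let $G(x)$ be the number of tilings of $\T\setminus\{0,x\}$
divided by the number of tilings of $\T$, with $G(0)=0$.

Third, for an {\sl activity} $h>0$, give each matching the weight
$h^{\#\text{monomers}}$.  The resulting measures converge as
$L\to\infty$, and their correlations decay exponentially, uniformly in
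$L$ \cite{HL,vdB}.  Let $\rho$ be the density of monomers.  The {\sl
screening cloud} is
\[
g_h(0)=\rho,\qquad
g_h(x)=\E[Q_x]-\E[Q_x\mid 0\text{ is a monomer}]\quad(x\ne0).
\]
We will see that it is a probability distribution.  A hat denotes the
Fourier transform, as in $\hat g_h(k)=\sum_xg_h(x)e^{\mathrm ik\cdot x}$.
A set $\mathcal H\subset(0,1)$ has {\sl logarithmic density one} if
$\int_\delta^1\mathbf 1_{\mathcal H}\,dh/h\sim\log(1/\delta)$ as
$\delta\to0$.

\begin{thm}\label{main}
For each $d\ge3$ there are positive constants $c$, $C$, and $k_0$ with
the following properties.
\begin{enumerate}
\item[(a)] In every subsequential limit of uniformly random tilings of
$\T$ as $L\to\infty$, the structure factor has a density on $|k|<k_0$,
and there
\[
c\,\Pi(k)\le S(k)\le C\,\Pi(k)
\]
as quadratic forms.
\item[(b)] For every subsequential limit of $G$ there is a number
$m\ge c$ such that $G(x)-m^2\mathbf 1_{\{\eps_x=-1\}}$ has an integrable
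Fourier transform, which lies between $c|k|^{-2}$ and $C|k|^{-2}$ for
$|k|<k_0$.
\item[(c)] There are a length $\xi(h)$, with
$ch^{-1/2}\le\xi(h)\le Ch^{-1/2}$, and a set $\mathcal H$ of
logarithmic density one such that, in infinite volume and for every
$k\in\R^d$,
\[
\lim_{h\to0,\ h\in\mathcal H}\hat g_h\bigl(k/\xi(h)\bigr)=\frac1{1+|k|^2}.
\]
\end{enumerate}
\end{thm}

The rest of this section discusses the theorem and sets up its proof.
Sections~\ref{sec-upper} and~\ref{sec-lower} prove parts (a) and (b).
Sections~\ref{sec-paths} and~\ref{sec-reconnect} study the paths formed
by two matchings, and Section~\ref{sec-conclusion} deduces part (c).
Section~\ref{sec-consequences} translates the theorem into real space,
and Section~\ref{sec-speculations} describes what remains open.

\subsection{Features of the result.}

The matrix $\Pi$ is the structure factor of white noise conditioned to
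have no divergence.  Its discontinuity at the origin is the ``pinch
point'' by which Coulomb phases are recognized in scattering
experiments.  Part (a) forces $S$ to be discontinuous as well, since a
continuous $S$ with $S(k)\tilde k=0$ would vanish at $k=0$.  Hence the
correlations between dominos are not absolutely summable.

In part (b), the upper bound and the positivity of $m$ are the results
of \cite{SS,Taggi} mentioned above.  We prove them again because we
also need them for $h>0$.  The lower bound is new.

In part (c) with $d=3$, the limiting distribution has density
$e^{-|x|}/(4\pi|x|)$.  The model has only the symmetries of the cube,
but the limit is invariant under all rotations.  Brydges \cite{Brydges}
proved Debye screening for a gas whose Coulomb interaction is part of
its definition.  Here the interaction has to be extracted from the
entropy of the tilings.

The theorem falls short of the full prediction in two ways.  We do not
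show that the constants $c$ and $C$ can be taken asymptotically equal,
and we do not remove the exceptional set in (c).

\subsection{Preparation for the proof.}

The constants $c$ and $C$ may change from line to line.  We allow each
vertex its own complex activity $y_x$.  Let $Z_y(A)$ be the sum, over
matchings of $\T\setminus A$, of the product of the activities of the
monomers.  We call the vertices of $A$ {\sl holes}, and put
\[
Z_y=Z_y(\emptyset),\qquad G_y(A)=Z_y(A)/Z_y,\qquad\sigma_x=G_y(\{x\}).
\]
If $y\equiv h\ge0$ we write $\sigma=\sigma_x$ and $G(x)=G_h(\{0,x\})$,
again with $G(0)=0$.  Then $\rho=h\sigma$, and each edge is occupied
with probability $p=G(e_1)=(1-\rho)/2d$.

\begin{lem}[Heilmann and Lieb \cite{HL}]\label{HL}
Let $x\notin A$.  If all $y_z$ have positive real part, then
$Z_y(A)\ne0$ and $Z_y(A\cup x)/Z_y(A)$ has positive real part.  For
arbitrary $y$ and $y'$,
\begin{equation}\label{paths}
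Z_y(A\cup x)\,Z_{y'}(A)=\sum_\gamma
y_\gamma\,Z_y(A\cup\gamma)\,Z_{y'}(A\cup\gamma).
\end{equation}
The sum is over self-avoiding paths in $\T\setminus A$ starting at $x$,
including the trivial path.  If $\gamma$ ends at $z$, then
$y_\gamma=y'_z$ when $\eps_z=\eps_x$, and $y_\gamma=y_z$ otherwise.
\end{lem}

The first claim follows by induction from the expansion of $Z_y(A)$ at
$x$.  For the second, superimpose the two matchings and let $\gamma$ be
the component of $x$.

Put $W_y(x,z)=\sum_{\gamma:x\to z}G_y(\gamma)^2$.  Taking $y'=y$ in
\eqref{paths} gives the first identity below.  Antisymmetrizing in $y$
and $y'$ and differentiating in $y_z$ gives the second.
\begin{equation}\label{ward}
\sigma_x=\sum_zy_zW_y(x,z),\qquad
G_y(\{x,z\})-\sigma_x\sigma_z=-\eps_x\eps_zW_y(x,z)\quad(z\ne x).
\end{equation}
It follows that $g_h(x)=hW_h(0,x)/\sigma$ is a probability
distribution, and that
\begin{equation}\label{psi}
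\psi(k):=\sum_x\Cov(Q_0,Q_x)e^{\mathrm ik\cdot x}=\rho\,(1-\hat g_h(k)).
\end{equation}

We also need the transfer matrix for constant activity $h\ge0$.  Slice
$\T$ into layers perpendicular to $e_1$, each a copy of
$\Lambda=(\Z/L\Z)^{d-1}$, and let $N=|\Lambda|$.  The state of the {\sl
gap} between two consecutive layers is the set $U\subset\Lambda$ of
dominos crossing it.  Let $T(U,U')$ be the total weight of the matchings
of $\Lambda\setminus(U\cup U')$ if $U\cap U'=\emptyset$, and $0$
otherwise.  Then $T$ is real and symmetric, and $Z_h=\tr T^L$.

Let $a_u^*$ be the operator that adds $u$ to $U$, and gives $0$ if
$u\in U$.  Then $Ta_u^*=a_uT$ is the transfer matrix of a layer with a
hole at $u$.  Thus $a_u^*$, inserted in a gap, makes a hole in the layer
on its left, and $a_u$ makes a hole in the layer on its right.

\subsection{Outline of the proof of Theorem~\ref{main}.}

Inserting unitary operators in the gaps cannot increase the partition
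function.  A domino amounts to two adjacent holes, and it turns out that
tilting the measure by the flow is, to first order, such an insertion.
This gives the upper bound in (a).  The operators that measure flow and
those that make holes fail to commute, so an uncertainty principle turns
the upper bound for each into a lower bound for the other.

Part (c) comes from the differential equation
\[
h\,\partial_h\hat g_h=\hat g_h(1-\hat g_h)+o(1).
\]
It says that the cloud is asymptotically the law of a L\'evy process at
an exponential time.  The bounds of Section~\ref{sec-upper} then force
the process to be Brownian motion at almost every scale.

The equation expresses the fact that the product of $\sigma$ at an even
vertex and at a nearby odd vertex hardly changes when the activities are
multiplied by bounded factors.  To prove that fact, we show that the
product is determined by the local statistics.  These can respond to the
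activities only if the long paths in a pair of matchings have a
preferred direction, and we rule that out by reconnecting the paths.

\section{Upper Bounds}\label{sec-upper}

Throughout this section the activity is a constant $h\ge0$.

\begin{prop}\label{domination}
We have $G_h(A)\le1$ for every $A$.  For $i\ne j$ and every real
function $\varphi$ on $\T$,
\[
\E\exp\sum_x\varphi(x)\bigl(J_i(x)+J_i(x+e_j)\bigr)
\le\exp\Bigl(C\sum_x\varphi(x)^2\Bigr).
\]
\end{prop}

\begin{proof}
Since $L$ is even, H\"older's inequality for traces gives
\begin{equation}\label{holder}
|\tr(M_1T\cdots M_LT)|\le\|M_1\|\cdots\|M_L\|\,\tr T^L.
\end{equation}
Taking each $M_l$ to be a product of operators $a_u^*$ proves the first
claim.

For the second we may assume $j=1$.  If $e=\{x,x+e_i\}$ and $e'=e+e_1$,
then $J_i(x)+J_i(x+e_1)=\eps_x(n_e-n_{e'})$.  Split the sum into four
parts according to the parities of $x_1$ and $x_i$.  By H\"older's
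inequality it is enough to treat one part, and within one part the
squares $e\cup e'$ are disjoint.

Let $u,v\in\Lambda$ be the positions of the ends of $e$, and put
$b=a_ua_v$.  Multiplying the weight of a matching by
$\exp(t(n_e-n_{e'}))$ is the same as inserting
\[
\bigl(1+(e^t-1)b^*\bigr)\bigl(1+(e^{-t}-1)b\bigr)=1+t(b^*-b)+O(t^2)
\]
in the gap between $e$ and $e'$.  Because $b^*-b$ is antisymmetric, this
operator has norm at most $\exp(Ct^2)$.  Now apply \eqref{holder}.
\end{proof}

Expand to second order, with $\varphi$ a plane wave.  This shows that
$S_{ii}(k)\le C$ whenever $|k_j|\le\pi/2$ for some $j\ne i$.  Together
with \eqref{gauss}, it gives
\begin{equation}\label{upper}
S(k)\le C\,\Pi(k)\quad(h=0),\qquad\psi(k)\le C|k|^2\quad(h>0),
\end{equation}
provided that at least two coordinates of $k$ lie in $[-\pi/2,\pi/2]$.

The next result is an infrared bound in the sense of Fr\"ohlich, Simon,
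and Spencer \cite{FSS}.  Bounds of this kind for dominos appear in
\cite{SS,Taggi}.  We will need the extra factor $1-2p$ when $d=3$.
Write $\bpi=(\pi,\dots,\pi)$.

\begin{lem}\label{infrared}
For $k\ne0$, both $\hat G(k)$ and $-\hat G(k+\bpi)$ are at most
$(1-2p)/|\tilde k|^2$.
\end{lem}

\begin{proof}
Cut every edge into two halves, each of which may be occupied or vacant.
Give a vertex weight $h$, $1$, or $0$ according as none, one, or more of
its half-edges are occupied.  Give each edge $e$ a weight specified by a
$2\times2$ matrix $M_e$, indexed by the states of its two halves.  Let
$Z(M)$ be the partition function, so that $Z(I)=Z_h$.

We claim that $|Z(M)|\le Z_h$ if every $M_e$ is unitary.  Among the
unitary maximizers of $|Z(M)|$, choose one with as many identity
matrices as possible, and suppose $M_e\ne I$.  Cut the torus in half
along two parallel hyperplanes, one of which bisects $e$.  Then $Z(M)$
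is the pairing of two vectors, one for each half, through a unitary
matrix.  By the Cauchy--Schwarz inequality, $|Z(M)|^2\le Z(M')Z(M'')$.
Here $M'$ and $M''$ each consist of one half, its complex conjugate
mirror image, and identity matrices on the cut.  Both are maximizers,
and one of them has more identity matrices than $M$.  This proves the
claim.

For $e=(x,z)$, take $M_e$ to be
\[
\begin{pmatrix}\cos v_e&-\sin v_e\\ \sin v_e&\cos v_e\end{pmatrix}
\qquad\text{or}\qquad
\begin{pmatrix}\cos v_e&\mathrm i\sin v_e\\
\mathrm i\sin v_e&\cos v_e\end{pmatrix}.
\]
The off-diagonal entries make a hole at $x$ or at $z$.  Introduce
commuting symbols $\partial_x$ with
$\langle\partial_x\partial_z\rangle=G(x-z)$.  The first-order term of
$\operatorname{Re}Z(M)$ vanishes.  Its second-order term involves only
products of insertions on distinct edges, and
$\langle(\partial_x\mp\partial_z)^2\rangle=\mp2p$.  The claim therefore
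gives
\[
\pm\Bigl\langle\Bigl(\sum_ev_e(\partial_x\mp\partial_z)\Bigr)^2\Bigr\rangle
\le(1-2p)\sum_ev_e^2 .
\]
Take $v_e=\cos(k\cdot x)-\cos(k\cdot z)$ in the first case, and $\eps_x$
times this in the second.
\end{proof}

\begin{prop}\label{order}
If $h=0$ and $L$ is large, then $\hat G(0)\ge cL^d$.  If $h>0$ is small
and $L\ge1/h$, then $c\le\sigma\le1$.
\end{prop}

\begin{proof}
Let $G_o$ be the restriction of $G$ to odd vertices, and let
$\theta(k)=d^{-1}\sum_i\cos k_i$.  By Lemma~\ref{infrared},
$\hat G_o\le(1-2p)/(2d(1-\theta))$ for $k\ne0$.  The Fourier
coefficients of $1$ and $\theta^2$ live on even vertices, so
\[
\frac43\,p=L^{-d}\sum_k\Bigl(\frac23+\theta\Bigr)^2\hat G_o(k)
\le\frac{25}9L^{-d}\hat G_o(0)
+\frac{1-2p}{2d}\Bigl(\frac{25}9I_d-\frac73\Bigr)+o(1),
\]
where $I_d$ is the mean of $1/(1-\theta)$ over $[-\pi,\pi]^d$.  This is
the expected number of visits of simple random walk to its starting
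point, and $I_3<1.52$, while $I_d\le I_4<1.24$ for $d\ge4$
\cite{Montroll}.  In every case
$(1-\frac1d)(\frac{25}9I_d-\frac73)<1.27<\frac43$.  Since
$2dp=1-O(h)$, we get $\hat G_o(0)\ge cL^d$.  For $h>0$, \eqref{ward}
gives $L^{-d}\hat G_o(0)\le\sigma^2/2+L^{-d}/h$.
\end{proof}

By \eqref{ward}, the Fourier transform of $W_h(0,\cdot)$ is
$-\hat G(k+\bpi)$ for $k\ne\bpi$.  At $k=\bpi$ it equals the limit of
the same expression as $L\to\infty$, but we will not need that value.
So for small $h$, $L\ge1/h$, and $0<|k|\le\pi/2$, we have proved
\begin{equation}\label{cloudbounds}
1-C|k|^2/h\le\hat g_h(k)\le Ch/|k|^2.
\end{equation}
Let $B_r=[-r,r)^d$.  Sum $W_h(0,\cdot)\ge0$ against the tent function
$r^{-d}\,\mathbf 1_{B_r}*\mathbf 1_{-B_r}$, whose Fourier transform is
nonnegative and vanishes at $\bpi$.  Using Lemma~\ref{infrared} for
$k\ne0$ and \eqref{ward} for $k=0$, we obtain
\begin{equation}\label{cluster}
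\sum_{z\in B_r}W_h(0,z)\le Cr^2\qquad(1\le r\le L/4).
\end{equation}

\section{Lower Bounds}\label{sec-lower}

In this section $h=0$ and $L$ is large.  Write $k=(k_1,q)$, with $|q|$
small.  Since $\hat G(k+\bpi)=-\hat G(k)$, Lemma~\ref{infrared} gives
\begin{equation}\label{Gbounds}
-C\le\hat G(k_1,q)\le C/|k|^2\qquad(k\ne0).
\end{equation}

For $u\in\Lambda$ define the Hermitian operators
\[
\mathsf J_u=\eps_u(a_u^*a_u-p),\qquad \mathsf X_u=a_u+a_u^*,\qquad
\mathsf Y_u=\mathrm i\eps_u(a_u-a_u^*).
\]
They satisfy $[\mathsf J_u,\mathsf X_u]=\mathrm i\mathsf Y_u$ and
$[\mathsf J_u,\mathsf Y_u]=-\mathrm i\mathsf X_u$, and operators at
different sites commute.  Write
$\mathsf J(q)=\sum_ue^{\mathrm iq\cdot u}\mathsf J_u$, and similarly for
the others.  Then
\begin{align}
S_{11}(k)&=\frac1{NZ_0}\sum_{n=0}^{L-1}\cos(k_1n)
\tr\bigl(\mathsf J(q)^*(-T)^n\mathsf J(q)T^{L-n}\bigr),\label{Strace}\\
R(k)&=\frac1{NZ_0}\sum_{n=0}^{L-1}\cos(k_1n)
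\tr\bigl(\mathsf X(q)^*T^n\mathsf X(q)T^{L-n}\bigr),\label{Rtrace}
\end{align}
where
\[
R(k)=(2+2\cos k_1)\hat G(k)+1-2p.
\]
Indeed, $\mathsf X_u$ makes a hole on one side of its gap or the other,
and the term $1-2p$ accounts for $\mathsf X_u^2=1$.

\begin{lem}\label{poisson}
Let $F(k_1)$ be a positive multiple of \eqref{Strace} or \eqref{Rtrace},
with $q$ fixed.  Then $F\ge0$.  Suppose that
\[
F(k_1)\le\frac{C\alpha^2}{k_1^2+\alpha^2}\qquad\text{and}\qquad
\frac1L\sum_{k_1}F(k_1)\ge c\alpha,
\]
where $\alpha$ is sufficiently small and $L\alpha$ is sufficiently
large.  Then $F(k_1)\ge c'\alpha^2/(k_1^2+\alpha^2)$, with $c'$
depending only on $c$ and $C$.
\end{lem}

\begin{proof}
Diagonalize $T$, and symmetrize under $n\mapsto L-n$; the terms $n=0$
and $n=L$ agree because $\mathsf J(q)$ and $\mathsf X(q)$ are normal.
This writes $F$ as a nonnegative combination of the functions
\[
\sum_{n=0}^{L-1}(r^n+r^{L-n})\cos(k_1n)
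=\frac{(1-r^L)(1-r^2)}{(1-r)^2+r\tilde k_1^2},\qquad-1\le r\le1,
\]
where $\pm r$ is a ratio of two eigenvalues.  The cases $r=\pm1$ are
interpreted by continuity.

The frequencies outside $\delta\alpha\le|k_1|\le\alpha/\delta$
contribute $O(\delta\alpha+1/L)$ to the mean of $F$.  So for a small
constant $\delta$, $F$ is bounded below by a constant at some $k_1^*$ in
this range.  The terms with $r<0$ are largest at $k_1=\pi$, and so
contribute at most $F(\pi)=O(\alpha^2)$.  The sum $F_+$ of the other
terms is therefore bounded below at $k_1^*$.  Since $F_+$ decreases in
$|k_1|$ and $\tilde k_1^2F_+$ increases, the lemma follows.
\end{proof}

Let $s(q)$ and $u(q)$ be the means over $k_1$ of $S_{11}(k_1,q)$ and
$R(k_1,q)$.  The use of the uncertainty principle in the next proof
follows Pitaevskii and Stringari \cite{PS}.

\begin{prop}\label{uncertainty}
For small $q\ne0$, we have $c|q|\le s(q)\le C|q|$ and
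$c/|q|\le u(q)\le C/|q|$.
\end{prop}

\begin{proof}
The upper bounds follow from \eqref{upper} and \eqref{Gbounds}, because
$|q|\ge2\pi/L$.  It remains to show that $s(q)u(q)\ge c$.

The functional $\langle M\rangle=\tr(MT^L)/Z_0$ is positive, and
\[
\langle\mathsf J(q)^*\mathsf J(q)\rangle=Ns(q),\qquad
\langle\mathsf X(q)^*\mathsf X(q)\rangle
=\langle\mathsf Y(q)^*\mathsf Y(q)\rangle=Nu(q).
\]
The middle equality holds because the total flow $\mathsf J(0)$ commutes
with $T^2$ and generates a rotation carrying $\mathsf X$ to $\mathsf Y$.
Let $M=\mathsf X(0)\mathsf Y(-q)/N$.  Then
\[
[\mathsf J(q),M]=\mathrm i\bigl(\mathsf Y(q)\mathsf Y(-q)-\mathsf X(0)^2\bigr)/N.
\]
Now $\|\mathsf X(0)\|\le N$ and $\|[\mathsf X(0),\mathsf Y(q)]\|\le2N$,
so $\langle M^*M\rangle^{1/2}$ and $\langle MM^*\rangle^{1/2}$ are both
at most $\sqrt{Nu(q)}+2$.  By the Cauchy--Schwarz inequality,
\[
u(0)-u(q)\le2\sqrt{Ns(q)}\,\bigl(\sqrt{Nu(q)}+2\bigr).
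\]
Proposition~\ref{order} gives $u(0)\ge R(0)/L\ge cN$, whereas
$u(q)\le CL=o(N)$.
\end{proof}

Apply Lemma~\ref{poisson} with $\alpha=|q|$ to $S_{11}$ and to $|q|^2R$.
For small $k$ with $|q|\ge L^{-1/2}$, we get
\begin{equation}\label{diagonal}
S_{11}(k)\ge c\,\Pi_{11}(k),\qquad\hat G(k)\ge c/|k|^2.
\end{equation}
To pass from the diagonal of $S$ to the whole matrix, we use a
monotonicity property.

\begin{lem}\label{monotone}
If $v\in\R^d$ has $v_1=0$, then $v\cdot S(k_1,q)v\ge v\cdot S(0,q)v$.
\end{lem}

\begin{proof}
The components $J_2,\dots,J_d$ involve only dominos that lie within
layers.  Let $T'$ be the transfer matrix of a layer weighted by the
Fourier mode $q$ of $v\cdot J$.  For $0<n<L$, the covariance of this
mode between layers $0$ and $n$ is
$(-1)^n\tr(T'^*T^{n-1}T'T^{L-n-1})/Z_0$.  After diagonalizing $T$, this
is minus a nonnegative combination of the sequences $r^{n-1}$ and
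$r^{L-n-1}$ with $|r|\le1$.  The lemma follows because
\[
\sum_{n=1}^{L-1}(1-\cos k_1n)r^{n-1}
=\frac{(1-r^L)(1+r)(1-\cos k_1)}{(1-r)(1-2r\cos k_1+r^2)}\ge0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(a) and (b)]
Consider small $k$ with at least two nonzero coordinates, each of size
at least $L^{-1/2}$.  We prove $S(k)\ge c\,\Pi(k)$ by induction on the
number of nonzero coordinates.

Suppose there are two.  If $k_l=0$, reflection in the $l$th coordinate
shows that $S_{lj}=0$ for $j\ne l$.  The remaining $2\times2$ block of
$S$ annihilates $\tilde k$, so it is a multiple of the corresponding
block of $\Pi$.  Hence \eqref{diagonal}, applied along each axis, is
enough.

Suppose there are more.  Given $i\ne j$, choose $l\notin\{i,j\}$ with
$k_l\ne0$, and let $k'$ be $k$ with its $l$th coordinate set to zero.
For $v\in\R^d$ put $v'=v-(v_l/\tilde k_l)\tilde k$.  By
Lemma~\ref{monotone} and induction,
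\[
v\cdot S(k)v=v'\cdot S(k)v'\ge v'\cdot S(k')v'
\ge c\,(v_i\tilde k_j-v_j\tilde k_i)^2/|\tilde k|^2.
\]
Summing over $i<j$ completes the induction.

Finally, let $L\to\infty$.  By \eqref{upper} and Lemma~\ref{infrared},
the nonzero small frequencies that we have excluded carry no mass in the
limit, and the only atoms of $\hat G$ come from $k=0$ and $k=\bpi$.
This proves (a), and also (b) with $m^2=2\lim L^{-d}\hat G(0)$.
\end{proof}

\section{Path Estimates}\label{sec-paths}

We turn to part (c).  From now on $h\to0$ along a sequence, $L\ge1/h$,
and
\[
y_x=he^{tf_x}.
\]
Here $f$ is any real function on $\T$ with $|f|\le1$, which may change
along the sequence.  A subscript $t$ refers to these activities, and
$\avg$ denotes the average over $x\in\T$.  Reflection positivity is no
longer available, so we use analyticity in $t$ to carry our estimates
over from $t=0$.

By Lemma~\ref{HL}, $\log(Z_t(A\cup x)/Z_t(A))$ is analytic for
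$|t|<3/2$, and its imaginary part is less than $\pi/2$ in absolute
value.  It therefore varies by at most a constant on $|t|\le1$.  Hence
\begin{equation}\label{harnack}
C^{-|A|}G_h(A)\le|G_t(A)|\le C^{|A|}G_h(A)\le C^{|A|}\qquad(|t|\le1).
\end{equation}
In particular, for real $t$ each vertex is a monomer with probability
$O(h)$.

\begin{lem}\label{transfer}
For $|t|\le1$ we have
$\sum_{\gamma:x\to z}|G_t(A\cup\gamma)|^2\le C^{|A|+1}$, where the paths
avoid $A$.  For real $t$ with $|t|\le\frac12$,
\[
W_t(x,z)\le C\,W_h(x,z)^{1/3}.
\]
\end{lem}

\begin{proof}
The case $z=x$ follows from \eqref{harnack}.  Otherwise, add $1$ to
$y_z$, which does not change $Z(A\cup\gamma)$ when $\gamma$ ends at $z$.
Then take the real part of \eqref{paths} with $y'=\bar y$.  All the
terms on the right are nonnegative, so
\[
\sum_{\gamma:x\to z}|G_t(A\cup\gamma)|^2\le
|G_t(A\cup x)+G_t(A\cup x\cup z)|\;|G_t(A)+G_t(A\cup z)|,
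\]
and \eqref{harnack} applies.

Each $\log|G_t(\gamma)|$ is harmonic in the closed unit disk.  For
$|t|\le\frac12$, harmonic measure seen from $t$ is $\frac13$ of the
uniform measure plus $\frac23$ of some probability measure $\nu$.  Thus
\[
|G_t(\gamma)|^2\le\bigl(G_h(\gamma)^2\bigr)^{1/3}
\Bigl(\int|G_s(\gamma)|^2\,d\nu(s)\Bigr)^{2/3}.
\]
Sum over $\gamma$, and use H\"older's inequality and the first claim.
\end{proof}

Now fix a real $t$ with $|t|\le\frac12$.  We look at our random objects
from a uniformly chosen vertex of $\T$, and pass to a subsequence along
which they converge locally.  We call the result a {\sl local limit}.

A subset of $\Z^d$ is {\sl thin} if it has $o(r^d)$ points in $B_r$.  A
matching of $\Z^d$ is {\sl balanced} if the following holds for each
$j$: when $B_{2r}$ is divided into cubes of side $2^{-j}r$, the mean of
$J$ over each cube tends to zero as $r\to\infty$ through powers of $2$.
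A change on a thin set does not affect this property.

\begin{prop}\label{limits}
In a local limit of two independent matchings $\omega$ and $\omega'$
with activities $y$, almost surely both are balanced tilings, and every
component of the multigraph $\omega+\omega'$ is thin.

For a fixed odd $v$, consider instead the matchings of
$\T\setminus\{x,x+v\}$ seen from $x$, with their weights divided by
$Z_t$.  Any local limit of this finite measure is carried by balanced
tilings of $\Z^d\setminus\{0,v\}$.
\end{prop}

\begin{proof}
Monomers disappear in both limits, by \eqref{harnack}.

Pack $\T$ with disjoint cubes of side $r$, and let $X$ be the sum over
these cubes of $|\sum J_i|$.  Proposition~\ref{domination}, applied to
every choice of signs for the cubes, gives
\[
\log\E_he^{X/r}\le CL^d/r^2.
\]
The relative entropy of the measure at $t$ with respect to the measure
at $0$ is $O(hL^d)$, by \eqref{harnack}.  The entropy inequality now
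gives $\E_tX\le CL^d(1/r+hr)$.  So in the limit the mean of $J$ over any
cube of side $r$ has expected absolute value $O(1/r)$.  The
Borel--Cantelli lemma shows that $\omega$ is balanced.

Next, superimpose a matching with holes at $x$ and $x'$ on a matching
without holes, and divide the weights by $Z_t^2$.  Suppose that the
component of $x$ reaches $z\notin\{x,x'\}$ along the path $\gamma$, and
let $\gamma^-=\gamma\setminus z$.  Deleting the edges of $\gamma$ shows
that the total weight of this event is at most
\[
\sum_\gamma\bigl(G_t(x'\cup\gamma)G_t(\gamma^-)
+G_t(x'\cup\gamma^-)G_t(\gamma)\bigr)
\le C\sum_{|z'-z|\le1}W_h(x,z')^{1/6},
\]
by the Cauchy--Schwarz inequality and Lemma~\ref{transfer}.  By
\eqref{cluster}, the mean of the right side over $z\in x+B_r$ is
$O(r^{-1/6})$, which is summable over powers of $2$.  A domino is the
same as two adjacent holes, so the components of $\omega+\omega'$ are
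thin.

Finally, take $x'=x+v$, and exchange the two matchings along the
components of $x$ and $x'$.  This preserves weights and moves both holes
to the second matching.  Thus in the limit, the matching with holes
differs on a thin set from a matching whose law is bounded by a constant
times that of $\omega$.
\end{proof}

\section{Reconnecting Paths}\label{sec-reconnect}

We first show that a balanced matching can be altered freely within a
finite set.  This plays the role of the patching theorem of \cite{CSW},
which is also proved by examining the obstructions in Hall's theorem.

\begin{lem}\label{flexible}
Let $\omega$ be a balanced matching of $\Z^d$ with finitely many
monomers.  Let $A$ be a finite set such that $\Z^d\setminus A$ has a
tiling and $\sum_{x\in A}\eps_x$ is the total charge of $\omega$.  Then
some tiling of $\Z^d\setminus A$ differs from $\omega$ in finitely many
edges.
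\end{lem}

\begin{proof}
Delete the dominos that meet $A$.  This leaves a matching of
$\Z^d\setminus A$ with equally many even and odd monomers.  Consider
walks in $\Z^d\setminus A$ that may leave an even vertex along any edge,
but must leave an odd vertex along its domino.  If such a walk leads
from an even monomer to an odd one, we can remove both by a finite
change.  So suppose that monomers remain and that there is no such walk.

Let $U$ be the set of vertices that can be reached from even monomers.
If $U$ were finite, its even vertices would outnumber their neighbors in
$\Z^d\setminus A$, and there could be no tiling.  So $U$ is infinite.
For the same reason, infinitely many vertices lead to odd monomers, so
the complement of $U$ is infinite too.

With finitely many exceptions, each edge leaving $U$ is vacant and
starts at an odd vertex.  All these edges therefore carry the same
nonzero flow out of $U$.  Let $P(r)$ be the number of edges in $B_r$
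that leave $U$, and let $\chi$ be a smooth cutoff at scale $r$, equal to
$1$ on $B_r$ and supported in $B_{2r}$.  Summing \eqref{gauss} against
$\chi\mathbf 1_U$ gives
\begin{equation}\label{perimeter}
P(r)\le C+C\,\Bigl|\sum_{e\subset U}\nabla_e\chi\;J(e)\Bigr|,
\end{equation}
and the same holds with $U$ replaced by its complement.  (The constants
may depend on $\omega$ and $A$.)  In particular $P(r)=O(r^{d-1})$.

Now let $r$ be a power of $2$, and replace $\mathbf 1_U\nabla\chi$ by
its mean on each cube of side $2^{-j}r$.  By the Poincar\'e inequality,
this changes the sum in \eqref{perimeter} by $O(2^{-j}r^{d-1})$.  Since
$\omega$ is balanced, we conclude that $P(r)=o(r^{d-1})$.

Apply \eqref{perimeter} once more, to whichever of $U$ and its
complement is smaller in $B_{2r}$.  By the isoperimetric inequality,
\[
P(r)\le C+CP(2r)^{d/(d-1)}/r\le C+4^{-d}P(2r)
\]
for all large $r$.  Iterating shows that $P$ is bounded.  Then $U$ or
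its complement is finite, which is a contradiction.
\end{proof}

Attach deterministic signs $s_x$ to the vertices of $\T$, and include
them in the local limit.  Fix a direction $i$ and a finite set of edges
$F$.  Define a function on directed edges by
\[
D(x,x+e_i)=-D(x+e_i,x)=s_x\,\mathbf 1_{\{F+x\,\subset\,\omega\cap\omega'\}},
\]
with $D=0$ in the other directions.  It depends on the two matchings
only through the multigraph $\omega+\omega'$.

\begin{prop}\label{drift}
In a local limit, almost surely the mean of $D$ along every infinite
path of $\omega+\omega'$ is zero.
\end{prop}

\begin{proof}
The limit is translation invariant, so moving the origin one step along
a directed infinite path preserves measure.  By the ergodic theorem,
each end of each infinite path has a {\sl drift}, namely the limiting
mean of $D$ in the outward direction, and the two ends of a path have
opposite drifts.  Call a multigraph with these properties {\sl
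consistent}.

On $\T$, the probability of a multigraph is a factor depending only on
its degrees, times $2$ for each path or cycle.  A change within a box
that preserves degrees therefore alters the probability by a bounded
factor, and this passes to the limit.  So almost surely {\sl every}
degree-preserving finite modification of $\omega+\omega'$ is consistent.

Suppose that some infinite path has drifts $\pm\beta\ne0$.  When
infinite paths exist they together have positive density, and each is
thin.  So there is a second one, say with drifts $\pm\beta'$.  Delete
one edge from each of the two, producing four rays.  Direct the edges of
$\omega$ from even to odd, and those of $\omega'$ from odd to even.  By
exchanging $\omega$ and $\omega'$ along some of the rays, we can make
all four point outward.  Both matchings remain balanced.  Now $\omega$
has two odd monomers, and $\omega'$ has two even ones.

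Work in the first three coordinates, with the others equal to zero.  Let
$A_0=\{0,1\}^3$, and define the {\sl terminals}
\[
A_1=\{(-1,0,0),(-1,1,1)\},\qquad A_2=\{(2,0,0),(2,1,1)\}.
\]
The complements of $A_0\cup A_1$ and $A_0\cup A_2$ can be tiled by
dominos parallel to $e_1$.  By Lemma~\ref{flexible}, finite changes turn
$\omega$ and $\omega'$ into tilings of these two complements.  Each
terminal then has an outgoing edge and no incoming edge, so it is the
start of an infinite ray.

The terminals are adjacent to the corners $000$, $011$, $100$, and $111$
of $A_0$.  We can join these corners in pairs in all three possible
ways:
\begin{gather*}
(000,100),\ (011,111);\qquad(000,010,011),\ (100,110,111);\\
(000,010,110,111),\ (011,001,101,100).
\end{gather*}
In each case the rest of $A_0$ can be covered by double edges.  Each
choice gives a finite modification of the original multigraph, and so is
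consistent.  Hence any two of the four rays have opposite drifts, and
all four drifts are zero.

Only finitely many paths have been affected.  Over their ends, add the
squared drifts of those that point outward and subtract the squared
drifts of those that point inward.  Just after we directed the four
rays, the total was $2\beta^2+2\beta'^2$.  Finite changes do not alter
it.  But now the rays contribute nothing, and neither does any doubly
infinite path.  This contradicts $\beta\ne0$.
\end{proof}

Let $\Pr_t(F)$ be the probability that all the edges of $F$ are
occupied.

\begin{prop}\label{local}
For every finite set of edges $F$,
\[
\avg|{\Pr}_t(F+x)-{\Pr}_0(F)|\to0.
\]
\end{prop}

\begin{proof}
Let $e=\{0,e_i\}\notin F$ and $F'=F\cup e$, and put
\[
\Delta_x={\Pr}_t(F+x)\,\partial_t{\Pr}_t(F'+x)
-{\Pr}_t(F'+x)\,\partial_t{\Pr}_t(F+x).
\]
If $f(\omega)$ denotes the sum of $f$ over the monomers of $\omega$, then
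\[
\Delta_x=\tfrac12\,\E\bigl[(n_{e+x}-n'_{e+x})\,
\mathbf 1_{\{F+x\,\subset\,\omega\cap\omega'\}}\,(f(\omega)-f(\omega'))\bigr].
\]
Given $\omega+\omega'$, its components are directed independently and
uniformly.  So in the last factor only the component of $e+x$ matters.
A cycle contributes $0$ to that factor, and a path contributes at most
$2$ in absolute value.  Taking $s_x=\eps_x\operatorname{sign}\Delta_x$,
we get
\[
\sum_x|\Delta_x|\le\E\sum_{\text{paths }\gamma}\Bigl|\sum_\gamma D\Bigr|.
\]
Replace $D$ by its mean over $n$ consecutive edges of $\gamma$.  The
error is $O(n)$ for each path, and the expected number of paths is
$O(hL^d)$.  Letting $h\to0$ and then $n\to\infty$, we conclude from
Proposition~\ref{drift} that $\avg|\Delta_x|\to0$.  This holds for each
real $t$ with $|t|\le\frac12$, and $\Delta_x$ is bounded, by
\eqref{harnack} and Cauchy's estimate.

Now use induction on the number of edges, passing to a subsequence along
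which $\Pr_0(F)$ converges.  If the limit is zero, the claim for $F'$
follows from \eqref{harnack}.  Otherwise \eqref{harnack} bounds
$\Pr_t(F+x)$ from below, and the claim follows by integrating
\[
\partial_t\frac{\Pr_t(F'+x)}{\Pr_t(F+x)}=\frac{\Delta_x}{\Pr_t(F+x)^2}.
\qedhere
\]
\end{proof}

\section{Conclusion of the Proof}\label{sec-conclusion}

\begin{lem}\label{product}
For real $t$ with $|t|\le\frac12$, we have
$\avg\log(\sigma_x(t)/\sigma)\to0$.
\end{lem}

\begin{proof}
Fix an odd $v$ and a large $r$.  Given a matching, let $A$ be the set of
vertices of $B_r$ that are not matched to vertices outside $B_r$.  If
$A$ contains $0$ and $v$ and has no monomers, let $\Phi$ be the number
of tilings of $A\setminus\{0,v\}$ divided by the number of tilings of
$A$.  Otherwise let $\Phi=0$.  This is a bounded local function.

The difference $G_t(\{0,v\})-\E_t\Phi$ is the normalized weight of those
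matchings with holes at $0$ and $v$ for which $B_r$ contains a monomer
or $A$ has no tiling.  By Proposition~\ref{limits} and
Lemma~\ref{flexible}, the average of this weight over translations tends
to zero when $h\to0$ and then $r\to\infty$.  The same is true at $t=0$.
Proposition~\ref{local} applies to $\Phi$ by inclusion and exclusion, so
\[
\avg|G_t(\{x,x+v\})-G_h(\{0,v\})|\to0.
\]

By \eqref{ward} and Lemma~\ref{transfer}, it follows that
\[
\avg|\sigma_x(t)\sigma_{x+v}(t)-\sigma^2|\le CW_h(0,v)^{1/3}+o(1).
\]
All the $\sigma_x(t)$ lie between positive constants, by
Proposition~\ref{order} and \eqref{harnack}.  So the same bound holds
for $|\avg\log(\sigma_x(t)/\sigma)|$.  Average over odd $v$ in a large
box and use \eqref{cluster}.
\end{proof}

\begin{prop}\label{logistic}
As $h\to0$, uniformly in $L\ge1/h$ and in $k$,
\[
h\,\partial_h\hat g_h(k)=\hat g_h(k)\bigl(1-\hat g_h(k)\bigr)+o(1).
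\]
\end{prop}

\begin{proof}
The functions $t\mapsto\avg\log(\sigma_x(t)/\sigma)$ are analytic and
uniformly bounded in the unit disk.  By Lemma~\ref{product} and Vitali's
theorem, their derivatives at $0$ tend to zero.  With $f\equiv1$, this
gives $h\,\partial_h\rho=\rho(1+o(1))$.

Now take $f_x=\eps_x\cos(k\cdot x)$, and let $\rho_x(t)=y_x\sigma_x(t)$
be the probability that $x$ is a monomer.  By \eqref{psi},
$\rho_x'(0)=f_x\psi(k)$.  Since $\sum_x\rho_x(t)=h\,\partial_h\log Z_t$,
we also have $\avg\rho_x''(0)=h\,\partial_h\psi(k)\avg f_x^2$.  Therefore
\[
o(1)=\avg(\log\rho_x)''(0)
=\Bigl(\frac{h\,\partial_h\psi}\rho-\frac{\psi^2}{\rho^2}\Bigr)\avg f_x^2.
\]
Here $\avg f_x^2\ge\frac12$.  Substituting $\psi=\rho(1-\hat g_h)$ gives
the result.  It is uniform because the sequence was arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(c)]
The bounds \eqref{cloudbounds} and the integrated form of
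Proposition~\ref{logistic} pass to infinite volume.  Let $h_n\to0$.  By
\eqref{cloudbounds}, the distributions $g_{h_n}$ are tight after
rescaling by $\sqrt{h_n}$, so we may assume that they converge.  Solving
the differential equation, we find a continuous function $K$ such that,
for all $\lambda>0$,
\begin{equation}\label{resolvent}
\hat g_{\lambda h_n}\bigl(\sqrt{h_n}\,k\bigr)\to\frac\lambda{\lambda+K(k)},
\qquad c|k|^2\le K(k)\le C|k|^2.
\end{equation}
The bounds \eqref{cloudbounds} exclude the other solutions, and give the
inequalities for $K$ when $\lambda\to0$ and $\lambda\to\infty$.

Each $\phi_\lambda=\lambda/(\lambda+K)$ is a characteristic function,
and $K=\lim_{\lambda\to\infty}\lambda(1-\phi_\lambda)$.  Thus $e^{-K}$
is the characteristic function of a limit of compound Poisson
distributions.  It has the symmetries of the cube, so the
L\'evy--Khintchine formula reads
\[
K(k)=a|k|^2+\int(1-\cos k\cdot x)\,d\nu(x),
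\]
where $\nu$ is a measure on $\R^d\setminus0$ with the same symmetries.
It follows that
\begin{equation}\label{doubling}
4K(k)-K(2k)=2\int(1-\cos k\cdot x)^2\,d\nu(x)\ge0.
\end{equation}

Define
\[
w(h)=\log\bigl(1/\hat g_h(\sqrt h\,e_1)-1\bigr),\qquad
\xi(h)^2=e^{w(h)}/h.
\]
Since \eqref{resolvent} holds along a subsequence of every sequence, $w$
is well defined and bounded for small $h$.  (For other $h$, put $w=0$.)
Moreover $w(\lambda h_n)\to\log(K(\sqrt\lambda\,e_1)/\lambda)$.  By
\eqref{doubling}, the function
\[
\delta(h)=\bigl(w(h)-w(4h)\bigr)+\bigl(w(2h)-w(8h)\bigr)
\]
has $\liminf_{h\to0}\delta(h)\ge0$.  On the other hand, its integrals
against $dh/h$ telescope, and so are bounded.  The logarithmic mean of
$|\delta|$ therefore tends to zero, and $\delta(h)\to0$ along some set
$\mathcal H$ of logarithmic density one.

If the $h_n$ belong to $\mathcal H$, then \eqref{doubling} is an
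equality at $k=e_1$ and at $k=\sqrt2\,e_1$.  So $\nu$ is carried by the
hyperplane $x_1=0$, and by symmetry $\nu=0$.  Thus $K(k)=a|k|^2$, with
$a=\lim e^{w(h_n)}$.  Taking $\lambda=1$ in \eqref{resolvent} completes
the proof.
\end{proof}

\section{Consequences of the Theorem}\label{sec-consequences}

\subsection{Correlations along an axis.}

The estimates of Section~\ref{sec-lower} also give pointwise bounds,
with the exponents of the dipolar and Coulomb laws.

\begin{cor}\label{axis}
Let $e=\{0,e_1\}$.  In the limits of Theorem~\ref{main}(a) and (b), for
all $n\ge1$,
\[
\Cov(n_e,n_{e+2ne_1})\ge c\,n^{-d},\qquad
G((2n+1)e_1)-m^2\ge c\,n^{2-d}.
\]
\end{cor}

\begin{proof}
On the torus, the covariance is the mean over $q$ of
$L^{-1}\sum_{k_1}S_{11}(k_1,q)\cos(2nk_1)$.  Each of these terms is
nonnegative, by \eqref{Strace}, because even powers of $T$ are positive
semidefinite.  By \eqref{upper}, for small $q$ the term is at least
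$s(q)-Cn|q|^2$.  Proposition~\ref{uncertainty} shows that this is at
least $c|q|$ when $n|q|$ is small.  Summing over such $q$ proves the
first bound.

Similarly, $G((2n+1)e_1)$ is the mean over $q$ of
\[
\frac1L\sum_{k_1}\hat G(k_1,q)\cos((2n+1)k_1)
=\frac{\tr\bigl(a(q)^*T^{2n}a(q)T^{L-2n}\bigr)}{NZ_0}\ge0.
\]
The terms $q=0$ and $q=(\pi,\dots,\pi)$ together contribute $m^2+o(1)$.
By \eqref{Gbounds}, for small $q\ne0$ the term is at least $u(q)/4-Cn$.
This is at least $c/|q|$ when $n|q|$ is small.
\end{proof}

\subsection{Fluctuations.}

In the plane the height function has logarithmic fluctuations.  The
corresponding statement here is that the flow fluctuates on the scale of
white noise.

\begin{cor}
Let $\varphi$ be a smooth vector field on $\R^d$ with compact support,
and let $\varphi^\perp$ be its orthogonal projection onto
divergence-free fields.  In the setting of Theorem~\ref{main}(a), all
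limit points of
\[
\Var\Bigl(r^{-d/2}\sum_x\varphi(x/r)\cdot J(x)\Bigr)
\]
as $r\to\infty$ lie between $c\|\varphi^\perp\|_2^2$ and
$C\|\varphi^\perp\|_2^2$.
\end{cor}

\begin{proof}
Use Parseval's identity.  The frequencies $|k|\ge k_0$ are negligible,
because $\hat\varphi$ decays rapidly and $S$ has finite total mass.
\end{proof}

For the charge we obtain a Gaussian limit.

\begin{cor}
Let $\varphi$ be a smooth function on $\R^d$ with compact support.  As
$h\to0$ in $\mathcal H$,
\[
(\rho\xi^d)^{-1/2}\sum_x\varphi(x/\xi)\,(Q_x-\E Q_x)
\]
converges to a centered normal random variable with variance
\[
\int|\hat\varphi(k)|^2\,\frac{|k|^2}{1+|k|^2}\,\frac{dk}{(2\pi)^d}.
\]
\end{cor}

\begin{proof}
The variance converges by \eqref{psi} and Theorem~\ref{main}(c).  Assume
$|\varphi|\le1$, and take $f_x=\eps_x\varphi(x/\xi)$.  By
\eqref{harnack}, $\partial_t\log Z_t=O(h\xi^d)$ in the unit disk.  So
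each cumulant of the unnormalized sum is $O(\rho\xi^d)$.  Since $d\ge3$,
we have $\rho\xi^d\to\infty$, and the normalized cumulants of order at
least three tend to zero.
\end{proof}

\section{Speculations}\label{sec-speculations}

We expect that $\rho\xi^2$ converges to a constant $\kappa$, that no
exceptional set is needed, and that
\[
S(k)=\kappa\,\Pi(k)+o(1),\qquad
\hat G(k)\sim\frac{m^2}{2\kappa|k|^2}.
\]
The first two statements would follow if the error in
Proposition~\ref{logistic} were integrable against $dh/h$.  Our proof
gives no rate, because it relies on the ergodic theorem.

The two displayed formulas seem to need more.  A vanishing fraction of
the paths could in principle carry a positive fraction of the variance
of the flow, and Proposition~\ref{drift} would not detect them.  A
quantitative form of that proposition looks like the natural next step
toward a Gaussian scaling limit for the flow itself.

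We have treated only tilings with zero mean flow.  Inside a large
region, the variational principle of \cite{CSW} prescribes a mean flow
that varies from place to place, just as the tilt does in the Aztec
diamond.  We conjecture that every mean flow in the interior of the
allowed range gives a Coulomb phase, with $\kappa$ replaced by a
positive definite matrix.  Reflection positivity is not available for
such flows, so the estimates of Sections~\ref{sec-upper}
and~\ref{sec-lower} would need new proofs.

\end{document}
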